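\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainclly}[mainthm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\SB}{\mathcal B}
\newcommand{\ST}{\mathcal T}
\newcommand{\SP}{\mathcal P}
\newcommand{\SN}{\mathcal N}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\title[Intermediate entropies of analytic diffeomorphisms]{Intermediate Entropies of Real-Analytic Diffeomorphisms in Dimension Three}
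\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok conjectured that a $C^2$-diffeomorphism has ergodic measures of every entropy below its topological entropy. Lin and Tian recently found $C^\infty$ counterexamples on all closed manifolds of dimension at least three. We prove that the conjecture holds for every real-analytic diffeomorphism of a closed 3-manifold, with no assumption of hyperbolicity, transitivity or genericity. In particular, such a diffeomorphism cannot be uniquely ergodic and have positive entropy.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{variational principle} expresses the topological entropy of a diffeomorphism $f$ of a closed manifold in terms of its ergodic measures:
$$h_{top}(f)=\sup\{h_\mu(f)\;;\;\mu\text{ is ergodic for }f\}.$$
It gives no information on the values taken below the supremum, and for a general homeomorphism there may be none. Whether smoothness forces these values to fill an interval is an old question.

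\begin{definition}
A map $f$ has the \emph{intermediate entropy property} if each number in $[0,h_{top}(f))$ is the entropy of some ergodic measure of $f$.
\end{definition}

The horseshoe theorem of Katok \cite{Katok,KM} gives this property for $C^2$-diffeomorphisms of surfaces, and it led to the following conjecture.

\begin{conj*}[Katok]
All $C^2$-diffeomorphisms of closed manifolds have the intermediate entropy property.
\end{conj*}

From dimension three on, a measure of positive entropy may have a zero Lyapunov exponent, and there may be no horseshoe at all. The known positive results need additional structure. They concern, for instance, skew products \cite{Sun}, homogeneous systems \cite{GSW}, systems with shadowing \cite{LiOp}, star flows \cite{LSWW}, and partially hyperbolic diffeomorphisms with minimal strong foliations \cite{YZ,DGRZ}. Arbieto, Oprocha and Rego \cite{AOR}, whose work is our starting point, realized the intermediate values on strictly ergodic subsystems for several classes of this kind.

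Lin and Tian \cite{LT} have since disproved the conjecture. On every closed manifold of dimension at least three they construct $C^\infty$-diffeomorphisms whose ergodic measures have exactly two entropies. Their construction uses a nonnegative function that vanishes exactly on a prescribed subshift of a horseshoe. Such functions are not available in the real-analytic category, and we show that the answer changes there.

\begin{mainthm}\label{thm:main}
Every real-analytic diffeomorphism $f$ of a closed real-analytic 3-manifold has the intermediate entropy property. More precisely, for each $0\le h_0\le h_{top}(f)$, the ergodic measures of entropy $h_0$ form a dense $G_\delta$ subset of the nonempty set of ergodic measures of entropy at least $h_0$.
\end{mainthm}

By \cite{LT}, analyticity cannot be replaced by $C^\infty$ on any 3-manifold. Herman asked whether a minimal or strictly ergodic diffeomorphism can have positive entropy \cite[p.~141]{Katok}, and he later built a minimal real-analytic example in dimension four \cite{Her}. Theorem~\ref{thm:main} settles the strictly ergodic case for analytic maps in dimension three.

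\begin{mainclly}
Every real-analytic diffeomorphism of a closed 3-manifold has an ergodic measure of zero entropy. If it is uniquely ergodic, or has only countably many ergodic measures, then its topological entropy is zero.
\end{mainclly}

Let us describe the proof. The problem is to lower the entropy of an ergodic measure $\mu$ with a zero exponent. If we cut typical orbits and glue them in a new order, we create errors in the center direction, and the dynamics does not damp these errors. We establish an alternative.
\begin{enumerate}
\item In the first case, nearby unstable manifolds twist with respect to the stable direction, or conversely. Then center errors can be corrected at an exponential rate. This gives an open family of curves that reproduces itself, as for the blenders of Bonatti and D\'iaz \cite{BD}.
\item In the second case there is no twist of first order. We show that typical stable and unstable manifolds then lie on common analytic surfaces. Gluing orbits inside these surfaces creates no center error.
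\end{enumerate}

The normalized charts that we use, and the idea of measuring the slope of the stable direction in them, are due to Tsujii and Zhang \cite{TZ} and to Eskin, Potrie and Zhang \cite{EPZ}. The latter authors prove, for $C^\infty$ maps, an alternative between quantitative non-integrability and joint integrability to every finite order. We need more on both sides: corrections of either sign at every small scale, and exact integrability. The closest earlier instance of analytic rigidity that we know is the theorem of Gao and Shen \cite{GS}. It states that, over an analytic expanding circle map, the optimizing measures of an analytic potential have zero entropy unless the potential is cohomologous to a constant. Other borrowed ideas are credited where they appear.

\begin{remark}
Theorem~\ref{thm:main} concerns measures. In the first case above we also obtain compact invariant sets with almost any prescribed entropy, but we do not prove the entropy flexibility of \cite{AOR}. The analytic case of the conjecture in dimension at least four is not treated here.
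\end{remark}

The paper is organized as follows. Section~\ref{sec:prelim} recalls known results and reduces Theorem~\ref{thm:main} to a statement on nonhyperbolic measures. Section~\ref{sec:tools} develops the tools and defines twisting. Section~\ref{sec:twist} treats twisting measures. Section~\ref{sec:flat} proves joint integrability in the remaining case, and Section~\ref{sec:glue} completes the proof.

\section{Preliminaries}\label{sec:prelim}

Throughout, $f$ is a real-analytic diffeomorphism of a closed 3-manifold $M$, and $x_k=f^k(x)$. We fix a metric $\mathfrak d$ for the weak$^*$ topology on probability measures. We write $B_n(x,\rho)$ for a Bowen ball and $D(r)$ for the complex disc of radius $r$ about $0$. Given a partition $P$, the \emph{$P$-name} of $x$ on an interval $I\subset\mathbb Z$ is the atom $P_I(x)$ of $P_I=\bigvee_{k\in I}f^{-k}P$.

\subsection{Smooth ergodic theory}
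We use the following known facts.
\begin{itemize}
\item[(E1)] \cite{Bo,Bu,Ne} The map $\nu\mapsto h_\nu(f)$ is upper semicontinuous. There is a function $h^*(\rho)$, tending to $0$ with $\rho$, such that $h_\nu(f)\le h_\nu(f,P)+h^*(\rho)$ for every invariant $\nu$ and every finite partition $P$ of diameter at most $\rho$. Likewise, the entropy of a compact forward invariant set exceeds by at most $h^*(\rho)$ the growth rate of the number of balls $B_n(x,\rho)$ needed to cover it.
\item[(E2)] \cite{BK} If $\mu$ is ergodic, then for almost every $x$,
$$\lim_{\rho\to0}\liminf_{n}-\tfrac1n\log\mu(B_n(x,\rho))=h_\mu(f).$$
\item[(E3)] \cite{Katok,KM} If $\mu$ is ergodic and hyperbolic, $h_\mu(f)>0$ and $\eta>0$, there is a horseshoe of entropy greater than $h_\mu(f)-\eta$ whose invariant measures are all $\eta$-close to $\mu$.
\item[(E4)] \cite{LY} Let $\mu$ be ergodic with exactly one positive exponent $\lambda^u$. There is a measurable partition $\xi^u$ such that almost every atom $\xi^u(x)$ is a bounded neighborhood of $x$ in $W^u(x)$, and $f^{-k}\xi^u$ increases to the partition into points. Its conditional measures satisfy, almost everywhere,
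$$\lim_{r\to0}\frac{\log\mu^u_x(B(x,r))}{\log r}=\frac{h_\mu(f)}{\lambda^u}.$$
The corresponding objects for $f^{-1}$ are denoted by $\xi^s$ and $\mu^s_x$.
\end{itemize}
On a stable or unstable manifold, ``almost every'' refers to the measure class defined by these conditional measures and their iterates. It has no atoms when $h_\mu(f)>0$.

\subsection{Proof of Theorem~\ref{thm:main}}
The theorem reduces to an approximate statement.

\begin{theorem}\label{thm:reduction}
Let $\mu$ be ergodic with entropy $h>0$, let $0<h_0<h$ and let $\eta>0$. There is an ergodic measure $\nu$ with $\mathfrak d(\nu,\mu)<\eta$ and $|h_\nu(f)-h_0|<\eta$.
\end{theorem}

Assuming this for the moment, we conclude by a category argument, as in \cite{LiOp}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (E1), the set $\mathcal E$ of ergodic measures of entropy at least $h_0$ is a nonempty $G_\delta$ subset of a compact metric space, hence a Baire space. For each $k$, the set $\{\nu\in\mathcal E;\ h_\nu(f)<h_0+1/k\}$ is open in $\mathcal E$. It is dense by Theorem~\ref{thm:reduction}, applied with a value slightly greater than $h_0$. Now intersect over $k$.
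\end{proof}

The rest of the paper proves Theorem~\ref{thm:reduction}. If $\mu$ is hyperbolic, it follows from (E3), since horseshoes have the intermediate entropy property. Otherwise, Ruelle's inequality for $f$ and $f^{-1}$ shows that the exponents of $\mu$ are
$$\lambda^u>0>-\lambda^s,$$
with one-dimensional Oseledets spaces $E^u,E^c,E^s$. It suffices to prove the theorem for an iterate of $f$ and an ergodic component of $\mu$, and then to average the resulting measure under $f$. We therefore assume from now on that $\lambda^u,\lambda^s\ge10$.

\section{The Geometry of Nonhyperbolic Measures}\label{sec:tools}

We fix $\eps>0$, small in terms of $\lambda^u$ and $\lambda^s$. The letter $C$ denotes constants that may change from line to line. In $C\eps$ and $O(\eps)$ the constants depend only on $\lambda^u$ and $\lambda^s$. Everything in this section also applies to $f^{-1}$, with $u$ and $s$ exchanged.

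\subsection{Charts and blocks}

\begin{lemma}\label{lem:charts}
There are an invariant set $X$ of full measure and a measurable family of holomorphic charts $\Psi_x$, $x\in X$, from a fixed large polydisc with coordinates $(u,c,s)$ to a complexification of $M$, with the following properties. They send real points to $M$, $\Psi_x(0)=x$, $\|D\Psi_x\|\le1$ and $\|(D\Psi_{x_k})^{-1}\|\le C(x)e^{\eps|k|}$. The maps $F_x=\Psi_{fx}^{-1}f\Psi_x=(F^u,F^c,F^s)$ satisfy:
\begin{enumerate}
\item On $D(10)^3$, the map $F_x$ and its inverse are $\eps$-close to $\diag(\pm e^{\lambda^u},\pm1,\pm e^{-\lambda^s})$ and its inverse. Also $DF_x(0)=\diag(a^u,a^c,a^s)$, and the means of $\log|a^u|$, $\log|a^c|$, $\log|a^s|$ are $\lambda^u$, $0$, $-\lambda^s$.
\item $F_x$ preserves the $u$-axis and the $s$-axis, and is linear on each.
\item On the $u$-axis, $\partial_cF^c=a^c$, $\partial_cF^s=0$ and $\partial_sF^s=a^s$. On the $s$-axis, $\partial_cF^c=a^c$, $\partial_cF^u=0$ and $\partial_uF^u=a^u$.
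\end{enumerate}
\end{lemma}

\begin{proof}
Take the usual Lyapunov charts \cite{KM}, built from a finite analytic atlas with a parameter much smaller than $\eps$. Rescaling them by a small tempered factor gives (1) on a very large polydisc. The graph transform gives holomorphic unstable and stable curves. We straighten these curves and linearize the dynamics on them by Koenigs' limit, which gives (2).

The derivative of $F_x$, divided by $a^c$, acts on holomorphic fields normal to the $u$-axis. It contracts the affine space of those fields that equal $\partial_c$ at $0$. So there is an invariant family of fields $(1+q(u))\partial_c+p(u)\partial_s$. In the quotient by this field, the same argument gives a section $n(u)\partial_s$ that is multiplied by $a^s$. Let $\tilde q,\tilde p,\tilde n$ be the corresponding functions of $s$ for $f^{-1}$. The change of coordinates
$$(u,c,s)\mapsto\big(u\tilde n(s)+c\tilde p(s),\ c(1+q(u)+\tilde q(s)),\ sn(u)+cp(u)\big)$$
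gives (3). All these changes are close to the identity and tangent to it at $0$.
\end{proof}

We write $a^u_k,a^c_k,a^s_k$ for the products of the diagonal entries along $k$ iterates. The \emph{$u$-axis of $x$} is $\Psi_x([-1,1]\times\{(0,0)\})$, a piece of $W^u(x)$, and the \emph{$s$-axis of $x$} is defined similarly.

A \emph{block} is a compact set $K\subset X$ on which the charts and the other measurable objects under discussion are continuous, and on which the almost everywhere limits under discussion are uniform. By the theorems of Lusin and Egorov, blocks exhaust $X$ up to a null set. Two points of $K$ are \emph{near} if their distance is below a small threshold depending on $K$. For near points, $\Psi_y^{-1}\Psi_x$ is as close to the identity as we wish. We write $K^u(x)$ for the set of points of $K$ near $x$ on its $u$-axis. We may assume that it is also the set of points of $K\cap\xi^u(x)$ near $x$. We define $K^s(x)$ likewise.

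The martingale theorem and ergodicity give the following fact.

\begin{lemma}\label{lem:density}
Let $\mu(S)>0$ and $p>0$. For almost every $x\in K$ there are infinitely many $k>0$ with $x_{-k}\in S$ and $\mu^s_{x_{-k}}(f^{-k}K^s(x))>1-p$.
\end{lemma}

\subsection{The graph transform}
Let $\SB$ be the Banach space of pairs $\gamma=(\gamma_c,\gamma_s)$ of real power series in $u$, where $\|\gamma\|$ is the sum of the absolute values of all the coefficients. Let $|\gamma|\le\|\gamma\|$ be the supremum of $|\gamma_c|$ and $|\gamma_s|$ on $D(1/10)$. Put
$$\ee=(1,0),\qquad\tau(\gamma)=\gamma_c(0),\qquad\gamma^0=\gamma-\tau(\gamma)\ee,\qquad\SB^0=\ker\tau.$$
Thus $\tau(\gamma)$ is the amount by which the graph of $\gamma$ misses the $s$-axis.

If $\gamma$ is holomorphic on $D(1/10)$ and $|\gamma|<8$, the image of its graph under $F_x$ contains the graph of a bounded holomorphic function $\ST_x\gamma$ on $D(3)$. The map $\ST_x$ is holomorphic and fixes $0$. It is $O(\eps)$-close to the diagonal operator that multiplies a monomial by $\pm e^{-w}$, where $w$ is the \emph{weight} of the monomial: $(u^j,0)$ has weight $j\lambda^u$, and $(0,u^j)$ has weight $\lambda^s+j\lambda^u$. By Cauchy's estimates the same closeness holds for the first two derivatives. By Lemma~\ref{lem:charts}, the operator $L_x=D\ST_x(0)$ has the form
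\begin{equation}\label{eq:L}
(L_xv)(a^uu)=\big(a^cv_c(u)+r_x(u)v_s(u),\ a^sv_s(u)\big),\qquad r_x(0)=0.
\end{equation}
Since $L_x\ee=a^c\ee$ and the $s$-axis is invariant, we get for $|\gamma|\le1$ and $\tau=\tau(\gamma)$
\begin{equation}\label{eq:T}
\begin{gathered}
\ST_x\gamma=a^c\tau\ee+\ST_x\gamma^0+O(\eps|\tau||\gamma|),\\
\ST_x\gamma^0\in\SB^0,\qquad\|\ST_x\gamma^0\|\le10^{-3}|\gamma^0|.
\end{gathered}
\end{equation}
We write $\ST^k$ and $L^k$ for compositions along an orbit. If $x,y$ are near points of a block and $\|\gamma\|\le1$, the graph of $\gamma$ in the chart of $x$ is also a graph over $D(3/4)$ in the chart of $y$. We then say that $\gamma$ is \emph{read in the chart of $y$}. This operation is holomorphic in $\gamma$ and continuous in $(x,y)$.

Let $y\in X$ lie on the $u$-axis of $x$, with coordinate $u_y$. By Lemma~\ref{lem:charts}(3), the plane spanned by $\partial_u$ and $\partial_c$ at $y$ is $E^u\oplus E^c$. So $E^s(y)$ is spanned, modulo $\partial_u$, by a vector $\partial_s+\mathfrak t(y)\partial_c$. Define
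$$\ell_y(v)=v_c(u_y)-\mathfrak t(y)v_s(u_y).$$
If $y\in K^u(x)$, then
\begin{equation}\label{eq:J}
\begin{gathered}
\tau(\gamma\text{ read in the chart of }y)=J(x,y)\,\ell_y(\gamma)+O(\|\gamma\|^2),\\
J(x,y)J(y,x)=1.
\end{gathered}
\end{equation}
Here $J(x,y)>0$ is the ratio, modulo $E^u$, of the vectors $\partial_c$ of the two charts at $y$. To prove the second identity, pull back by $Df^{-k}$ the vectors $\partial_c$ of the chart of $x$ at the points $x$ and $y$. By \eqref{eq:L}, and because $y_{-k}$ approaches $x_{-k}$ exponentially fast, their lengths modulo $E^u$ have ratio tending to $1$. The same holds for the chart of $y$, and the identity follows.

Let $\Gamma_x$ be the set of points $x'\in X$ on the $s$-axis of $x$ such that the germ of $W^u(x')$ at $x'$ is the graph of some $\gamma_{x'}\in\SB^0$ with $\|\gamma_{x'}\|\le1$. Then $f\Gamma_x\subset\Gamma_{fx}$ and $\gamma_{fx'}=\ST_x\gamma_{x'}$.

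\begin{lemma}\label{lem:depth}
Let $K$ be a block, $x\in K$, and $x'=\Psi_x(0,0,\delta)\in K^s(x)$ with $\delta\ne0$. Then $x'\in f^k\Gamma_{x_{-k}}$ for some $k\ge(1-C\eps)\big|\log|\delta|\big|/\lambda^s$. In particular $K^s(x)\subset\Gamma_x$.
\end{lemma}

\begin{proof}
Fix a block $K_0$ of measure greater than $1/2$. On $K$, the frequency of backward visits to $K_0$ converges uniformly. Put $k_1=(1-\eps)\big|\log|\delta|\big|/(\lambda^s+\eps)$. For $k\le k_1$, the point $x'_{-k}$ is on the $s$-axis of $x_{-k}$, at distance at most $|\delta|^\eps$. For some $k\in[(1-\eps)k_1,k_1]$, both points are in $K_0$, and they are near. Read the $u$-axis of $x'_{-k}$ in the chart of $x_{-k}$ and apply $\ST$ once.
\end{proof}

\subsection{Names}
The next construction is due to Ma\~n\'e \cite{Ma}.

\begin{lemma}\label{lem:mane}
There is a countable partition $\SP$ of finite entropy with the following property. Let $K$ be a block and $n$ be large. If $x\in K$ and $x'\in X$ have the same $\SP$-name on $[-n,0]$, then in the chart of $x$ the germ of $W^u(x')$ at $x'$ lies on the graph of some $\gamma\in\SB$ with
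\begin{equation}\label{eq:parallel}
\|\gamma\|\le1,\qquad\|\gamma^0\|\le|\tau(\gamma)|/10+2^{-n}.
\end{equation}
The symmetric statement holds for names on $[0,n]$ and stable manifolds.
\end{lemma}

\begin{proof}
Fix a block $K_0$ of positive measure. Cut the set of points of $K_0$ with return time $r$ into at most $C^r$ pieces, so small that two points $x,x'$ of one piece are near, and $x'_k$ has coordinates at most $\eps$ in the chart of $x_k$ for $0\le k\le r$. Add $M\setminus K_0$. The resulting partition has finite entropy, because the return time is integrable. Let $\SP$ be its join with the analogous partition for $f^{-1}$.

At the first visit to $K_0$ after time $-n$, which occurs before time $-n/2$, read the $u$-axis of the iterate of $x'$ in the chart of the iterate of $x$. Then apply $\ST$ repeatedly. The resulting graphs $\gamma_k$ pass through $x'_k$, so by \eqref{eq:T} their norms remain $O(\eps)$. By \eqref{eq:T} again,
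$$\|\gamma_{k+1}^0\|\le10^{-3}|\gamma_k^0|+C\eps|\tau(\gamma_k)|,\qquad|\tau(\gamma_{k+1})|\ge|\tau(\gamma_k)|/2.$$
These inequalities imply \eqref{eq:parallel}.
\end{proof}

We write $I(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{lem:info}
For every partition $P$ of finite entropy, $I(P_{[0,n]};\xi^u)=o(n)$. Consequently $-\frac1n\log\mu^u_x(P_{[0,n]}(x))\to h_\mu(f,P)$ in probability.
\end{lemma}

\begin{proof}
For the first statement we may assume that $P$ refines $\SP$. Refine $\xi^u$ by a countable partition to obtain a partition $\xi$ whose atom $\xi(x)$ lies on the $u$-axis of $x$. If $y\in\xi(x)\cap P_{[0,n]}(x)$, then $y_k$ stays on the $u$-axis of $x_k$ until the last visit to $K_0$ before time $n$. Hence $\dist(x,y)\le e^{-\lambda^un+o(n)}$. By (E4) and Fatou's lemma, $H(P_{[0,n]}|\xi)\ge hn-o(n)$, whereas $H(P_{[0,n]})\le hn+o(n)$.

Thus $\log\big(\mu^u_x(P_{[0,n]}(x))/\mu(P_{[0,n]}(x))\big)$ has mean $o(n)$. Its negative part has bounded mean, so it is $o(n)$ in probability. The Shannon--McMillan--Breiman theorem gives the second statement.
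\end{proof}

The measure $\mu$ need not have local product structure. The following lemma is our substitute, in the spirit of the asymptotic product structure of \cite{BPS}. Put $R=6\max(\lambda^u,\lambda^s)/h$.

\begin{lemma}\label{lem:share}
Let $K$ be a block, let $S_m\subset K$ be measurable sets, and let $n_m=O(m)$ be positive integers. Draw $x$ according to $\mu$, and then $x^0,\dots,x^N$ independently according to $\mu^s_x$. With probability tending to $1$ as $m\to\infty$, the following implication holds.

If $x\in S_m$ and all $x^i\in K^s(x)$, then there is a set of positive measure of points $y\in S_m\cap K^u(x)$ such that
\begin{enumerate}
\item $e^{-Rm}\le\dist(x,y)\le e^{-m}$;
\item for each $i$, a set of positive measure of points $z^i\in K^s(y)$ have the same $\SP$-name on $[-n_m,0]$ as $x^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the tuple of names of the $x^i$. For a tuple $\mathbf w$, let $A_{\mathbf w}$ be the set of $y\in S_m$ that satisfy (2) for the names $\mathbf w$. Let $I_{\mathbf w}$ be the set of $x\in A_{\mathbf w}$ for which the points $y\in A_{\mathbf w}$ satisfying (1) form a $\mu^u_x$-null set. Almost surely, if the implication fails, then $x\in I_W$.

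Cover $M$ by $Ce^{3m}$ cells of diameter at most $e^{-m}$. If a cell contains a point $x\in I_{\mathbf w}$, then $\mu^u_x$-almost every point of $A_{\mathbf w}$ in the cell lies in $B(x,e^{-Rm})$. By (E4), this ball has $\mu^u_x$-measure at most $e^{-5m}$. Hence $\mu(I_{\mathbf w})\le Ce^{-2m}$ for all $\mathbf w$. So the event $\{x\in I_W\}$ would have probability at most $Ce^{-2m}$ if $x$ and $W$ were independent. By the monotonicity of relative entropy, its true probability is at most
$$\frac{I(W;x)+\log2}{2m-\log C}.$$
Finally $I(W;x)\le(N+1)I(\SP_{[-n_m,0]};\xi^s)=o(m)$, by Lemma~\ref{lem:info} for $f^{-1}$.
\end{proof}

\subsection{Twisting}
We now identify the directions along which the curves $\ST^k\gamma_{x'}$ approach $0$. Fix $\theta_0\in(0,1]$ such that every weight $w\le\lambda^s$ is at distance at least $3\theta_0$ from every different weight. We assume that $\eps$ is small compared with $\theta_0$.

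\begin{lemma}\label{lem:V}
There are a weight $0<w\le\lambda^s$, nonzero finite-dimensional spaces $V_x\subset\SB^0$ with $L_xV_x=V_{fx}$, and vectors $v(x,x')\in V_x$, defined measurably for almost every $x$ and almost every $x'\in\Gamma_x$, such that the following holds with constants independent of the points.
\begin{enumerate}
\item The essential range of $v(x,\cdot)$ spans $V_x$, $v(fx,fx')=L_xv(x,x')$, and
$$\|v(x,x')\|\le C,\qquad\|\ST^k\gamma_{x'}-L^kv(x,x')\|+\|\ST^k\gamma_{x'}\|^2\le Ce^{-(w+\theta_0)k}.$$
\item Every $v\in V_x$ is within $C\eps\|v\|$ of a combination of monomials of weight $w$, and $\|L^kv\|\ge C^{-1}e^{-(w+C\eps)k}\|v\|$.
\item Every $v\in V_x$ is holomorphic on $D(3)$, and $v_s$ is a constant, which vanishes if $w<\lambda^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a weight $w\le\lambda^s$, let $\Pi_w$ be the projection onto the monomials of weight at most $w$, and consider the cone
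$$\mathcal C_w=\{\gamma\in\SB^0\setminus\{0\};\ \|\gamma-\Pi_w\gamma\|\le\|\Pi_w\gamma\|\}.$$
On the unit ball, $\ST$ preserves this cone. An orbit $\gamma_k=\ST^k\gamma$ that enters it decays no faster than a multiple of $e^{-(w+C\eps)k}$. An orbit that never enters it satisfies $\|\gamma_k\|\le2e^{-(w'-C\eps)k}$, where $w'$ is the next weight. For $x'\ne x$ the orbit of $\gamma_{x'}$ enters $\mathcal C_{\lambda^s}$, because $\gamma_s(0)$ is multiplied by $a^s$ at each step. Let $w$ be the least weight such that it enters $\mathcal C_w$ for a set of pairs $(x,x')$ of positive measure. For almost every pair we then have $\|\gamma_k\|\le2e^{-(w-C\eps)k}$, so
$$n_k:=\gamma_{k+1}-L\gamma_k=O(\|\gamma_k\|^2)=O(e^{-(w+2\theta_0)k}).$$

Exponential dichotomies persist under small perturbations \cite[\S7.6]{Henry}. So $L$ has an invariant splitting $\SB^0=\SB^-_x\oplus\SB^w_x\oplus\SB^+_x$ that is $O(\eps)$-close to the splitting by weights less than, equal to and greater than $w$, with the same rates up to $C\eps$. The first two spaces are finite-dimensional, and $L$ is invertible on them. Let $\pi^-,\pi^w,\pi^+$ be the projections, and put
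$$v(x,x')=\pi^w\gamma_0+\sum_{k\ge0}L^{-(k+1)}\pi^wn_k.$$
Then $\pi^w\gamma_k-L^kv(x,x')$ and $\pi^+\gamma_k$ are $O(e^{-(w+\theta_0)k})$, by summing geometric series. So is $\pi^-\gamma_k$, which equals $-\sum_{i\ge k}L^{-(i+1-k)}\pi^-n_i$ in view of the decay of $\gamma_i$. In particular $v(x,x')\ne0$ if the orbit enters $\mathcal C_w$.

Let $V_x\subset\SB^w_x$ be the span of the essential range of $v(x,\cdot)$. Since $L_xV_x\subset V_{fx}$, its dimension does not decrease along orbits, so it is constant and positive. This proves (1) and (2). The backward iterates of $v\in V_x$ grow at a rate at most $w+C\eps$, and (3) follows from the second component of \eqref{eq:L}.
\end{proof}

Let $V^0_x$ be the space of those $v\in V_x$ such that $\ell_y(v)=0$ for almost every $y$ on the $u$-axis of $x$. The invariance of $E^s$ gives $L_xV^0_x\subset V^0_{fx}$, so $\dim V^0_x$ is almost everywhere constant.

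\begin{definition}
The measure $\mu$ \emph{twists} for $f$ if $V^0_x=\{0\}$ almost everywhere.
\end{definition}

\section{Intermediate Entropies and Twisting Measures}\label{sec:twist}

In this section we assume that $\mu$ twists for $f$. Theorem~\ref{thm:reduction} then follows from the next result and the variational principle.

\begin{theorem}\label{thm:twist}
For $0<h_0<h$ and $\eta>0$, there is a compact invariant set $\Lambda$ with $|h_{top}(f|_\Lambda)-h_0|<\eta$, all of whose invariant measures are $\eta$-close to $\mu$.
\end{theorem}

For $\gamma\in\SB$, let $[\gamma]_x\subset M$ be the arc given by the real graph of $\gamma$ over $[-1/2,1/2]$ in the chart of $x$. Note that $f[\gamma]_x\supset[\ST_x\gamma]_{fx}$. The next proposition says that center errors can be corrected at an exponential rate.

\begin{proposition}\label{prop:steer}
There is $\kappa\in(0,1)$ such that the following holds for all large $T$ and every block $Z$ with $\mu(Z)\ge1-\kappa$. For some $t\in[0,T]$, there is a set of measure at least $\kappa$ of points $x$ such that, whenever $\|\gamma\|<\kappa$, the set $f^{T-t}[\gamma]_x$ contains an arc $[\gamma']_z$ with $z\in Z$ and $\|\gamma'\|\le e^{-\kappa T}$.
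\end{proposition}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Fix $h_0<h_1<h$, a small $\rho>0$, and then a much smaller $\beta>0$. Take a block $K$ with $\mu(K)>1-\kappa/4$. Split it into finitely many cells with this property: for $y,p$ in one cell, any sufficiently small $\gamma$ in the chart of $y$, when read in the chart of $p$ and transformed by $\ST_p$, has norm less than $\kappa$. Discard the null cells.

Let $n$ be large and $T=\lfloor\beta n\rfloor$. By (E2) and the ergodic theorem, there is $Y\subset K$ with $\mu(Y)>1-\kappa/2$ such that every $y\in Y$ has the following properties:
\begin{itemize}
\item $\mu(B_n(y,3\rho))\le e^{-h_1n}$, and the $n$-th empirical measure of $y$ is $\rho$-close to $\mu$;
\item $|a^c_k(y)|\le e^{\kappa T/4}$ for $k\le2n$;
\item the orbit of $y$ visits every cell at some time in $[n+T/2,n+T]$.
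\end{itemize}
Partition $M$ into $Ce^{3\kappa T}$ boxes of diameter at most $e^{-\kappa T}$, and keep those in which $Y$ has measure at least $e^{-4\kappa T}$. In each kept box, list $\lceil e^{h_0n}\rceil$ points of $Y$ that are $(n,3\rho)$-separated. This is possible if $4\beta<h_1-h_0$. Let $Z\subset K$ be a compact subset of the kept boxes with $\mu(Z)\ge1-\kappa$. Proposition~\ref{prop:steer} gives a time $t$ and a point $p$ in one of the cells such that its conclusion holds at $x=fp$. Let
$$\mathcal U=\{[\gamma]_{fp};\ \|\gamma\|<\kappa\}.$$

The image of an arc of $\mathcal U$ under $f^{T-t}$ contains an arc $[\gamma']_z$ as in the proposition. Let $y$ be any listed point in the box of $z$. Read $\gamma'$ in the chart of $y$, and let $\gamma_k$ be its successive graph transforms along the orbit of $y$. We have $|\gamma_0|=o(1)$ as $n\to\infty$, and $|\tau(\gamma_0)|\le Ce^{-\kappa T}$. By \eqref{eq:T}, as long as $|\tau(\gamma_k)|\le e^{-\kappa T/2}$ and $k\le2n$, the sum of the $|\gamma_k|$ is $o(1)$, and hence $|\tau(\gamma_{k+1})|\le Ce^{-3\kappa T/4}$. By induction $|\gamma_k|=o(1)$ for all $k\le2n$. We stop at a visit of $y$ to the cell of $p$ during $[n+T/2,n+T]$. One more iterate gives an arc of $\mathcal U$.

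Thus every arc of $\mathcal U$ has $\lceil e^{h_0n}\rceil$ subarcs, each mapped onto an arc of $\mathcal U$ by an iterate of order between $n$ and $n+3T$. After $T-t$ steps, these subarcs $\rho$-shadow the distinct listed points of one box during $n$ steps.

Let $\Lambda_0$ be the compact set of points whose forward orbit can be cut into segments of length between $T-t+n$ and $n+3T$, each of which, after its first $T-t$ steps, $\rho$-shadows a listed point during $n$ steps. The set $\Lambda_1=\bigcup_{0\le k\le n+3T}f^k\Lambda_0$ is compact and forward invariant. Iterating the construction of subarcs gives $e^{h_0nk}$ points of $\Lambda_0$ that are $(k(n+3T),\rho/2)$-separated. On the other hand, a segment has at most $e^{h_0n+C(\rho)T}$ descriptions to precision $\rho$. By (E1),
$$\frac{h_0}{1+3\beta}\le h_{top}(f|_{\Lambda_1})\le h_0+C(\rho)\beta+h^*(2\rho).$$
If $\rho$ and $\beta$ are small, all invariant measures on $\Lambda_1$ are $\eta$-close to $\mu$. Take $\Lambda=\bigcap_{k\ge0}f^k\Lambda_1$.
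\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
Suppose that the proposition is false. Then its conclusion fails along a sequence of triples $(\kappa,T,Z)$ with $\kappa\to0$ and $e^{-\kappa T}\le\kappa$. We omit the index, and limits and $o(\cdot)$ refer to this sequence.

Call a compact set \emph{$t$-good} if its image under $f^{T-t}$ contains an arc $[\gamma']_z$ with $z\in Z$ and $\|\gamma'\|\le e^{-\kappa T}$, and \emph{$t$-bad} otherwise. Define
$$d_t(x)=\min\big(\kappa,\ \inf\{\|\gamma\|;\ [\gamma]_x\text{ is $t$-bad}\}\big).$$
The arcs $[\gamma']_z$ form a compact family, so badness is an open condition and $d_t$ is measurable. By assumption, $\mu\{d_t=\kappa\}<\kappa$ for all $t$. The graph transform sends $t$-bad arcs to $(t+1)$-bad arcs, so \eqref{eq:T} gives
\begin{equation}\label{eq:d}
d_{t+1}(fx)\le(1+\kappa)|a^c(x)|\,d_t(x)\quad\text{if }d_t(x)<\kappa.
\end{equation}
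In all cases $d_{t+1}(fx)\le2d_t(x)$. Also $d_T\ge e^{-\kappa T}$ on $Z$.

Given $\eta>0$, call $x$ \emph{$t$-rigid} if $d=d_t(x)$ is positive and:
\begin{enumerate}
\item[(R1)] there is a $t$-bad arc $[\gamma]_x$ with $\|\gamma-\sigma d\,\ee\|\le\eta d$ for some sign $\sigma$;
\item[(R2)] if $|\gamma|\le d/\eta$ and $|\tau(\gamma)|\le(1-\eta)d$, then the real graph of $\gamma$ over $(-1/10,1/10)$ is contained in no $t$-bad set.
\end{enumerate}
Proportions of pairs $(x,t)$ refer to the product of $\mu$ with the uniform measure on $\{0,\dots,T\}$.

\begin{claim}\label{cl:rigid}
If $\eta\to0$ slowly enough, the proportion of pairs $(x,t)$ such that $x$ is $t$-rigid tends to $1$.
\end{claim}

\begin{proof}
For $x\in f^{-T}Z$ put $g_t=\log\big(|a^c(x_t)|\,d_t(x_t)/d_{t+1}(x_{t+1})\big)$. Then
$$\sum_{t<T}g_t\le\kappa T+\log|a^c_T(x)|.$$
Moreover $g_t\ge-1$, and $g_t\ge-\kappa$ unless $d_t(x_t)=\kappa$. Since the center exponent is zero, the average of $|g_t|$ over $(x,t)$ tends to $0$.

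Fix $\eta$ and a large integer $j$. Outside a vanishing proportion of pairs $(x,t)$, we therefore have $d_{t-j}(x_{-j})<\kappa$ and
$$d_t(x)=(1+o(1))|a^c_j(x_{-j})|\,d_{t-j}(x_{-j}),\qquad d_{t+j}(x_j)=(1+o(1))|a^c_j(x)|\,d_t(x).$$
Apply $\ST^j$ to a $(t-j)$-bad arc of almost minimal norm. By \eqref{eq:T} we get a $t$-bad arc with $|\tau(\gamma)|\le(1+o(1))d$ and $\|\gamma^0\|\le(10^{-j}+o(1))d$. Its norm is at least $d$, and (R1) follows. If $\gamma$ is as in (R2), then \eqref{eq:T} gives
$$\|\ST^j\gamma\|\le|a^c_j(x)|\,d\,\big(1-\eta+10^{-j}/\eta+o(1)\big)<d_{t+j}(x_j),$$
and (R2) follows. A diagonal argument lets $\eta$ tend to $0$.
\end{proof}

\begin{claim}\label{cl:three}
Along a subsequence, there are times $t$ and $t$-rigid points $x^0,x^1,x^2$ of a fixed block $K$, all converging to one point $x$, with the following properties.
\begin{enumerate}
\item Put $d=d_t(x^0)$. In the chart of $x^0$, the $u$-axis of $x^i$ is the graph of $d(v_i+o(1))$, where $v_0=0,v_1,v_2$ are distinct vectors of $V_x$ of norm at most $1/10$.
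\item For every $v\in V_x\setminus\{0\}$ there is $y\in K^u(x)$ with $\ell_y(v)\ne0$ which, for each $i$, is a limit of $t$-rigid points $y^i\in K^u(x^i)$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\SN_m(x)$ be the norm of $L^m\colon V_{x_{-m}}\to V_x$. By Lemma~\ref{lem:V} and \eqref{eq:T}, there is $c_0>0$ such that
$$c_0\SN_m(x)\le\SN_{m+1}(x)\le\SN_m(x)/2,\qquad\SN_{m+1}(fx)\ge c_0\SN_m(x).$$
Fix $c_1\in(0,1)$ with $c_1\|v(\cdot,\cdot)\|\le1/10$. Let $m_t(x)$ be the least $m$ such that $\SN_m(x)\le c_1d_t(x)$. Since $d_{t+1}(fx)\le2d_t(x)$, the integer $t-m_t(x_t)$ increases by at most a constant $C_1$ at each step. For $x\in f^{-T}Z$ it goes from a negative value to $T-o(T)$, so it takes at least $T/C_1-o(T)$ distinct values in $[0,T]$. Consequently, if $\mu(S)>1-1/(2C_1)$, then
\begin{equation}\label{eq:pointer}
x_{-m_t(x)}\in S\quad\text{for a proportion at least $1/(3C_1)$ of the pairs }(x,t).
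\end{equation}

We choose such a set $S$, and $p>0$, with the following property. For $z\in S$ and any seminorm on $V_z$ with maximum $1$ on the unit ball, there are two subsets of $\Gamma_z$ of $\mu^s_z$-measure greater than $p$ such that, for $z^1$ in the first and $z^2$ in the second, the vectors $0,v(z,z^1),v(z,z^2)$ are $p$-separated for the seminorm. This is possible for the following reason. By equivariance, the essential range of $v(z,\cdot)$ on $\xi^s(z)\cap\Gamma_z$ contains arbitrarily small sets that span $V_z$. So each seminorm takes two different positive values on it. The set of these seminorms is compact, so some $p(z)>0$ works for all of them.

Next, let $K$ be a block. For almost every $x\in K$ and every $v\in V_x\setminus\{0\}$,
\begin{equation}\label{eq:twistK}
\mu^u_x\{y\in K^u(x);\ \ell_y(v)\ne0\}>0.
\end{equation}
Indeed, by twisting and invariance, $\{y;\ \ell_y(v)\neq0\}$ has positive measure in every neighborhood of $x$. Its $\mu^u_x$-measure is lower semicontinuous in $v$, so it has a positive lower bound depending only on $x$. Now \eqref{eq:twistK} follows from Lemma~\ref{lem:density} for $f^{-1}$.

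Let $K'\subset K$ be a block on which \eqref{eq:twistK} holds and on which $x\mapsto\mu^u_x|_{K^u(x)}$ is weak$^*$ continuous. Choose $K$ and $K'$ so that $(1+1/p)\mu(M\setminus K')<1/(4C_1)$. Let $R_t$ be the set of $t$-rigid points $x\in K'$ for which $\mu^u_x$ gives mass at most $\eta'$ to the points that are not $t$-rigid. If $\eta'\to0$ slowly, Claim~\ref{cl:rigid} shows that the average of $\mu(K'\setminus R_t)$ over $t$ tends to $0$.

By \eqref{eq:pointer} and Doob's maximal inequality for the partitions $f^m\xi^s$, there are $t$ and $x^0\in R_t$ such that, with $m=m_t(x^0)$ and $z=f^{-m}x^0$, we have $z\in S$ and $\mu^s_z(f^{-m}R_t)>1-p$. Apply the property of $S$ to the seminorm $\|L^m\cdot\|/\SN_m(x^0)$. It gives points $x^i=f^mz^i\in R_t$ for $i=1,2$. Since $m\to\infty$, Lemma~\ref{lem:V} gives
$$\gamma_{x^i}=L^mv(z,z^i)+o(\SN_m(x^0)),\qquad c_0c_1d\le\SN_m(x^0)\le c_1d.$$
A convergent subsequence satisfies (1). For (2), take $y$ in the set in \eqref{eq:twistK} and in the support of $\mu^u_x|_{K^u(x)}$, and use weak$^*$ continuity.
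\end{proof}

We now reach a contradiction. By (R2), if a $t$-bad arc, read in the chart of a near $t$-rigid point $z$, is the graph of some $\gamma$ with $|\gamma|=O(d)$, then
\begin{equation}\label{eq:compare}
|\tau(\gamma)|\ge d_t(z)-o(d).
\end{equation}
Apply this to the arc given by (R1) at $x^0$, read at $x^i$, and then to the arc at $x^i$, read at $x^0$. Since $\tau(v_i)=0$, we get $d_t(x^i)=d+o(d)$.

Two of the three points, say $x^i$ and $x^j$, have the same sign $\sigma$ in (R1). Put $v=v_j-v_i$, take $y,y^i,y^j$ from Claim~\ref{cl:three}(2), and let $J=J(x,y)$. Note that $0<|\ell_y(v)|<1$. Apply \eqref{eq:compare} to the arc at $x^i$ read at $y^i$, and then to the arc at $y^i$ read at $x^i$. By \eqref{eq:J} we get $d_t(y^i)=Jd+o(d)$.

In the chart of $x^i$, the bad arc at $x^j$ is the graph of $d(\sigma\ee+v+o(1))$. Reading it at $y^i$, we obtain from \eqref{eq:J} and \eqref{eq:compare} that $|\sigma+\ell_y(v)|\ge1$. Exchanging $i$ and $j$ gives $|\sigma-\ell_y(v)|\ge1$. These two inequalities are incompatible with $0<|\ell_y(v)|<1$.
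\end{proof}

\section{Joint Integrability of Non-Twisting Measures}\label{sec:flat}

Theorem~\ref{thm:reduction} is symmetric in $f$ and $f^{-1}$. So from now on we assume that $\mu$ twists for neither map, and that $\lambda^u\le\lambda^s$. We construct surfaces containing the unstable manifolds, first formally and then analytically. We then show that they also contain the stable manifolds.

\subsection{Formal surfaces}
For an integer $A\ge0$, consider the following property.
\begin{itemize}
\item[$(U_A)$] For almost every $x$ there is $G^A_x(u,s)=\sum_{i=1}^A\alpha_{i,x}(s)u^i$, with $\alpha_{i,x}$ bounded and holomorphic on $D(2)$, such that for almost every $x'\in\Gamma_x$ the curve $\gamma=\gamma_{x'}$ satisfies
$$\gamma_c(u)-G^A_x(u,\gamma_s(u))=O(u^{A+1}).$$
\end{itemize}
The coefficients are unique by the identity theorem. They vanish at $s=0$, because the curves $\gamma_{x'}$ accumulate at $0$. Put $\theta=\theta_0/(2\lambda^s)$.

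\begin{lemma}\label{lem:line}
Suppose that $(U_A)$ holds and $(A+1)\lambda^u>\lambda^s$. Then $V_x$ is spanned by one vector $v_x$, whose $s$-component is $1$. On a block $K$, for almost every $x$ and almost every $x'=\Psi_x(0,0,\delta)\in K^s(x)$,
$$\|\gamma_{x'}-\delta v_x\|\le C|\delta|^{1+\theta}.$$
The symmetric statement holds for $f^{-1}$.
\end{lemma}

\begin{proof}
Let $v\in V_x$ have $v_s=0$. Write $v$ as a linear combination of vectors $v(x,x')$ with $x'$ typical. Apply $(U_A)$ to the curves $\ST^k\gamma_{x'}$ at the times when $x_k$ lies in a fixed block, and linearize. Since $(L^kv)_s=0$, Lemma~\ref{lem:V}(1) shows that the coefficients of $(L^kv)_c$ of degree at most $A$ are $O(e^{-(w+\theta_0)k})$. Every monomial $(u^i,0)$ of weight $w$ has $i\le A$, so Lemma~\ref{lem:V}(2) forces $v=0$. Hence $V_x$ is a line, and $w=\lambda^s$ by Lemma~\ref{lem:V}(3).

By Lemmas~\ref{lem:depth} and~\ref{lem:V}(1), $\gamma_{x'}$ is within $C|\delta|^{1+\theta}$ of a multiple of $v_x$. The value of its $s$-component at $0$ identifies the multiple.
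\end{proof}

Since $\mu$ does not twist for $f$, there is $v\in V^0_x\setminus\{0\}$. The constant $v_s$ is not zero, for otherwise $v_c$ would have infinitely many zeros in $[-1,1]$. Thus $\mathfrak t(y)=v_c(u_y)/v_s$ for almost every $y$, and this is property $(U_1)$ for $f^{-1}$. As $2\lambda^s>\lambda^u$, Lemma~\ref{lem:line} applies to $f^{-1}$. Let $v^*_x$ be the vector that it provides. On a block, for almost every $y=\Psi_x(\Delta,0,0)\in K^u(x)$, the stable manifold of $y$ is the graph over the $s$-axis of
\begin{equation}\label{eq:first}
\sigma_y=\Delta v^*_x+O(|\Delta|^{1+\theta}).
\end{equation}
Since $\mu$ does not twist for $f^{-1}$ either, \eqref{eq:J} for $f^{-1}$ gives the following for almost every $x'\in K^s(x)$: when $\sigma_y$ is read in the chart of $x'$,
\begin{equation}\label{eq:miss}
\text{it has size $O(|\Delta|)$, and its $c$-component at $s=0$ is }O(|\Delta|^{1+\theta}).
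\end{equation}
This first-order estimate implies flatness to all orders.

\begin{proposition}\label{prop:formal}
Property $(U_A)$ holds for every $A$. Moreover, along the $s$-axis, $F_x$ maps the graph of $G^A_x$ to that of $G^A_{fx}$ up to $O(u^{A+1})$.
\end{proposition}

\begin{proof}
We prove by induction that $(U_A)$ holds, with $\sup|\alpha_{i,x_k}|\le e^{o(k)}$ as $k\to\infty$. The case $A=0$ is trivial. Assume the case $A$. For $x'\in\Gamma_x$ with coordinate $s$, let $\omega_x(s)$ be the coefficient of $u^{A+1}$ in $\gamma_c-G^A_x(u,\gamma_s)$. We must show that $\omega_x$ agrees almost everywhere with a holomorphic function.

\smallskip\noindent\emph{Step 1: an equation for $\omega$.}
Let $r(u,s)$ be the value of $F^c-G^A_{fx}(F^u,F^s)$ at the point $(u,G^A_x(u,s),s)$. By Lemma~\ref{lem:charts}(3), for almost every curve $\gamma_{x'}$,
$$r(u,\gamma_s(u))+a^c\omega_x(s)u^{A+1}=\omega_{fx}(a^ss)(a^uu)^{A+1}+O(u^{A+2}).$$
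By the identity theorem, $r=b_x(s)u^{A+1}+O(u^{A+2})$. This proves the invariance statement, and it gives
\begin{equation}\label{eq:omega}
(a^u)^{A+1}\omega_{fx}(a^ss)=a^c\omega_x(s)+b_x(s).
\end{equation}
Here $b_x$ is holomorphic on $D(2)$ and $\sup|b_{x_k}|\le e^{o(k)}$. Put $\rho_k=(a^u_k)^{A+1}/a^c_k$, so that $|\rho_k|\le e^{C_Ak}$. Iterating,
$$\omega_x(s)=\rho_j\,\omega_{x_j}(a^s_js)-\sum_{k<j}\frac{\rho_k}{a^c(x_k)}\,b_{x_k}(a^s_ks).$$
Remove from each term of the sum its Taylor polynomial of degree less than $N$. If $N$ is large, the remaining series converges to a bounded holomorphic function $S_x$ on $D(2)$. Hence, for distinct typical points $s^0,\dots,s^N$, the divided differences satisfy
\begin{equation}\label{eq:divided}
[s^0,\dots,s^N](\omega_x+S_x)=\lim_{j\to\infty}\rho_j\,[s^0,\dots,s^N]\big(\omega_{x_j}(a^s_j\,\cdot)\big).
\end{equation}

\smallskip\noindent\emph{Step 2: the limit is zero.}
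For large $m$, put $j=\lfloor m/M_1\rfloor$ and $\delta=|a^s_j|$. Choose $M_1$ large, and then $N$ large, so that $|a^u_j|\le e^{m/4}$ and, whenever $e^{-Rm}\le|\Delta|\le e^{-m/2}$,
\begin{equation}\label{eq:params}
e^{C_Aj}\le|\Delta|^{-\theta/4},\qquad\delta^{-(A+2)^2}\le|\Delta|^{-\theta/4},\qquad\delta^N\le|\Delta|^2.
\end{equation}
Let $K$ and $K_1$ be blocks. Apply Lemma~\ref{lem:share} with $S_m=K\cap f^{-j}K_1$ and $n_m=\lceil3Rm\rceil$. Consider a typical tuple with $x\in K$ and $x^i=\Psi_x(0,0,s^i)\in K^s(x)$ such that, for infinitely many $m$, we have $x\in S_m$ and the conclusion of that lemma holds. The tuples excluded by this condition have probability at most $\mu(M\setminus K_1)$. So as $K_1$ grows we cover almost all tuples. In this step constants may depend on the tuple and on $K_1$, but not on $m$.

Take typical points $y=\Psi_x(\Delta_0,0,0)$ and $z^i$ from Lemma~\ref{lem:share}. In the chart of $x^i$, the unstable manifold of $z^i$ is a graph $\gamma$ that satisfies \eqref{eq:parallel}. It meets $\sigma_y$ at $z^i$, so \eqref{eq:miss} gives $|\tau(\gamma)|\le C|\Delta_0|^{1+\theta}+2\|\gamma^0\|$. Together with \eqref{eq:parallel}, this yields $\|\gamma\|\le C|\Delta_0|^{1+\theta}$.

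Now apply $f^j$ and work in the chart of $x_j$. The point $y_j\in K_1$ has coordinate $\Delta=a^u_j\Delta_0$, which is in the range of \eqref{eq:params}. Let $\gamma^i$ be the curve of $f^jx^i$, and put $s_i=a^s_js^i$. The unstable manifold of $f^jz^i$ is within $C2^j|\Delta_0|^{1+\theta}\le C|\Delta|^{1+\theta}$ of $\gamma^i$. Let $U(s)$ be the $u$-component of $\sigma_{y_j}$. By \eqref{eq:first}, $U(s)=\Delta(1+O(s))$, and the $u$-coordinate of $f^jz^i$ is
$$u_i=U(s_i)(1+O(\Delta)).$$

Over a bidisc of fixed size, the graph of $G^A_{y_j}$ becomes, in the chart of $x_j$, a graph $c=G^A_{x_j}(u,s)-H(u,s)$, where $H=\sum_kH_k(s)u^k$ is bounded. By $(U_A)$ at $y_j$, it has contact of order $A$ with the unstable manifold of $f^jz^i$. So on a fixed disc,
\begin{multline}\label{eq:contact}
\gamma^i_c(u)-G^A_{x_j}(u,\gamma^i_s(u))+H(u,\gamma^i_s(u))\\
=(u-u_i)^{A+1}q_i(u)+O(|\Delta|^{1+\theta}),
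\end{multline}
where $q_i$ is holomorphic and bounded.

We compare Taylor coefficients at $u=0$, using the following consequence of Lagrange interpolation. If a bounded holomorphic function on a fixed disc is $O(\zeta)$ at $s_0,\dots,s_N$, where $\zeta\ge\delta^N$, then its $r$-th derivative is $O(\zeta\delta^{-r})$ at these points.

The coefficient of $u^k$ in $H(u,\gamma^i_s(u))$ is $H_k(s_i)$ plus a bounded combination of derivatives of $H_0,\dots,H_{k-1}$ at $s_i$, of orders at most $k$. For $k<A$, the coefficient of $u^k$ on the right of \eqref{eq:contact} is $O(|\Delta|^{1+\theta})$. By induction on $k$ and \eqref{eq:params}, the functions $H_0,\dots,H_{A-1}$ and their derivatives up to order $A+1$ are $O(|\Delta|^{1+\theta/2})$ at the points $s_i$. The coefficient of $u^A$ then gives
$$H_A(s_i)=-(A+1)u_iq_i(0)+O(|\Delta|^{1+\theta/2}).$$
In particular the derivatives of $H_A$ up to order $A+1$ are $O(|\Delta|^{1/2})$ at the $s_i$. So the coefficient of $u^{A+1}$ gives
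$$\omega_{x_j}(s_i)+H_{A+1}(s_i)=q_i(0)+O(|\Delta|^{1/2}).$$
Eliminating $q_i(0)$, we find
$$\omega_{x_j}(s_i)=g(s_i)+O(|\Delta|^{\theta/2}),\qquad g=-H_{A+1}-\frac{H_A}{(A+1)U}.$$
The function $g$ is holomorphic and $O(1/|\Delta|)$ on a fixed disc. So the expression under the limit in \eqref{eq:divided} is at most
$$Ce^{C_Aj}\big(|\Delta|^{\theta/2}+\delta^N/|\Delta|\big)\le C|\Delta|^{\theta/4},$$
and the limit is zero.

\smallskip\noindent\emph{Step 3: conclusion.}
By Step 2, $\omega_x+S_x$ agrees with a polynomial almost everywhere on $K^s(x)$. So $\omega_x$ agrees there with a bounded holomorphic function $\alpha_{A+1,x}$ on $D(2)$. By the identity theorem, this function does not depend on $K$ and satisfies \eqref{eq:omega}. Therefore $f$ maps the subset of $\Gamma_x$ where $\omega_x\ne\alpha_{A+1,x}$ into the corresponding subset of $\Gamma_{fx}$. These subsets meet $K^s(x)$ in null sets, so they are null by Lemma~\ref{lem:density}.

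Finally, iterate \eqref{eq:omega} from $x_k$ until the next visit to a set on which $\sup|\alpha_{A+1}|$ is bounded. This takes $o(k)$ steps and gives $\sup|\alpha_{A+1,x_k}|\le e^{o(k)}$.
\end{proof}

In particular, the conclusions of Lemma~\ref{lem:line} now hold for $f$.

\subsection{Convergence}
We next pass from formal to analytic surfaces. The argument combines the dynamics with interpolation, as in the theory of separately holomorphic functions \cite{Si}.

\begin{proposition}\label{prop:conv}
For almost every $x$, the series $G_x=\sum_{i\ge1}\alpha_{i,x}(s)u^i$ converges on $D(r(x))\times D(2)$ for some $r(x)>0$.
\end{proposition}

\begin{proof}
Say that $P_x(m,E)$ holds if there is a holomorphic function $G$ on $D(e^{-m})\times D(2)$ with $|G|\le1$ such that, for almost every $x'\in\Gamma_x$, the curve $\gamma=\gamma_{x'}$ satisfies
$$|\gamma_c(u)-G(u,\gamma_s(u))|\le e^{-Em}\quad\text{on }D(e^{-m}).$$
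By $(U_A)$ with $A\ge E$ and the Schwarz lemma, for each $E$ there are blocks of almost full measure on which $P_x(m,E)$ holds for all large $m$. We will transport this information to a value of $m$ that does not depend on $E$.

We first choose interpolation nodes. Let $K$ be a block, and let $x^0,x^1,\dots$ be independent samples from the normalized restriction of $\mu^s_x$ to a small neighborhood of $x$ in $K^s(x)$. Let $s^i$ be their coordinates. By Lemma~\ref{lem:line}, applied at $x^i$, we have almost surely
\begin{equation}\label{eq:nodes1}
|\gamma_{x^i}-\gamma_{x^l}|\le C|s^i-s^l|.
\end{equation}
By (E4) there is $\beta_0>0$ such that the conditional expectation of $|s^i-s^l|^{-\beta_0}$ given $x^i$ is bounded. By Markov's inequality and a union bound, for $C$ large the following holds with positive probability:
\begin{equation}\label{eq:nodes2}
\prod_{l\le n,\ l\ne i}|s^i-s^l|\ge C^{-n}\qquad\text{for all }0\le i\le n.
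\end{equation}
So there are nodes that satisfy \eqref{eq:nodes1} and \eqref{eq:nodes2} and avoid any given null set. Let $B$ be a set of points $x$ on which the constants are uniform. Such sets exhaust $X$ up to a null set.

\begin{claim}\label{cl:double}
There is $C$ such that, for $x\in B$, all large $m$, all $E\ge1$ and $\sqrt m\le j\le2\sqrt m$,
$$P_{x_j}(2m,E)\ \Longrightarrow\ P_x\big(m,(1-C/\sqrt m)E\big).$$
The threshold on $m$ does not depend on $E$.
\end{claim}

\begin{proof}
Put $\delta=|a^s_j|$, so that $e^{-Cj}\le\delta\le e^{-9j}$. Put $\zeta=e^{-2Em}$, and define $b$ by $\delta^{b+1}<\zeta\le\delta^b$. Then $b\le E\sqrt m$. Let $(c_i(u),s_i(u))=\ST^j\gamma_{x^i}$. By \eqref{eq:nodes1}, on a disc $D(r_1)$ with $r_1=\delta/C$ we have
$$|s_i(u)-s_l(u)|\ge\delta|s^i-s^l|/2.$$
On this disc, every curve $\gamma=\ST^j\gamma_{x'}$ with $x'\in\Gamma_x$ satisfies $|\gamma_s|\le2\delta$ and $|\gamma_c(u)|\le|u|$.

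For $u\in D(r_1)$ and $|s|\le3\delta$, let $\widetilde G(u,s)$ be the polynomial in $s$ that takes the value $c_i(u)$ at $s_i(u)$ for $0\le i\le b$. Write it in Newton's form:
$$\widetilde G=\sum_{n=0}^bQ_n,\qquad Q_n(u,s)=\big([s_0(u),\dots,s_n(u)]\,c\big)\prod_{i<n}(s-s_i(u)).$$
For $\gamma$ as above, let $\mathcal R(u)=\gamma_c(u)-\widetilde G(u,\gamma_s(u))$. By \eqref{eq:nodes2},
$$|Q_n|\le C^{n+1}|u|,\qquad|\mathcal R|\le C^{b+1}\qquad\text{on }D(r_1).$$
On $D(e^{-2m})$, the interpolated values are within $\zeta$ of those of the function given by $P_{x_j}(2m,E)$, whose divided differences are bounded. Hence, for $n\le b$ and almost every $\gamma$,
$$|Q_n|\le C^{n+1}\delta^n,\qquad|\mathcal R|\le C^{b+1}\zeta\qquad\text{on }D(e^{-2m}).$$
Let $r_2=e^{-m+C_2j}$, where $C_2$ is fixed below. The three circles theorem gives, on $D(r_2)$,
$$|Q_n|\le C^{n+1}\delta^{\beta n},\qquad|\mathcal R|\le C^{b+1}\zeta^\beta,\qquad\text{where }\beta\ge\tfrac12-C/\sqrt m.$$
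Use the bound $C^{n+1}|u|$ for $n\le\sqrt m$, and the last bound on $Q_n$ for larger $n$. We obtain on $D(r_2)$
\begin{equation}\label{eq:interp}
|\widetilde G|\le e^{-m+C\sqrt m},\qquad|\mathcal R|\le e^{-Em+CE\sqrt m}.
\end{equation}

It remains to pull back by $\Phi=F_{x_{j-1}}\circ\dots\circ F_x$. Let $|u|<e^{-m}$, $|c|\le e^{-2m/3}$ and $|s|<2$. By Lemma~\ref{lem:charts}(3), for a suitable $C_2$,
$$|\Phi^u|<r_2,\qquad|\Phi^c-a^c_jc|\le r_2,\qquad|\Phi^s|\le3\delta.$$
So $g=\Phi^c-\widetilde G(\Phi^u,\Phi^s)$ is defined there and equals $a^c_jc+O(e^{-m+C\sqrt m})$. By Rouch\'e's theorem its zero set is a holomorphic graph $c=G(u,s)$. By the maximum principle, $|c-G|\le C|g|/|a^c_j|$. On almost every curve $\gamma_{x'}$, the function $g$ obeys the bound for $\mathcal R$ in \eqref{eq:interp}. This proves the claim.
\end{proof}

Let $x\in B$ be typical, let $m_0$ be large, and put $m_i=2^im_0$. By the ergodic theorem we can choose times $0=t_0<t_1<\cdots$ with $x_{t_i}\in B$ and $\sqrt{m_i}\le t_{i+1}-t_i\le2\sqrt{m_i}$; note that $t_i\le5\sqrt{m_i}$. Given $E\ge2$, for some large $i$ we can instead choose $t_i$ so that $P_{x_{t_i}}(m_i,E)$ holds. Since $\prod_i(1-C/\sqrt{m_i})\ge1/2$, Claim~\ref{cl:double} yields $P_x(m_0,E/2)$.

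Now let $E\to\infty$. By Montel's theorem, some holomorphic graph over $D(e^{-m_0})\times D(2)$ contains almost every curve $\gamma_{x'}$ over $D(e^{-m_0})$. By uniqueness, its coefficients are the $\alpha_{i,x}$.
\end{proof}

\subsection{Joint integrability}
Let $\Sigma_x$ be the graph of $G_x$ in the chart of $x$. Near $x$ it contains both axes. By Proposition~\ref{prop:formal}, $f$ maps its germ along the $s$-axis into $\Sigma_{fx}$. On a block $K$ these surfaces have uniform size. So for near points $x,y\in K$, the surface $\Sigma_x$ is a graph over a fixed bidisc in the chart of $y$. We write $x\sim y$ if this graph coincides with $\Sigma_y$ there.

\begin{proposition}\label{prop:joint}
For almost every $x\in K$, we have $x\sim x'$ for almost every $x'\in K^s(x)$, and $x\sim y$ for almost every $y\in K^u(x)$.
\end{proposition}

\begin{proof}
The surfaces $\Sigma_x$ and $\Sigma_{x'}$ both contain the unstable germs of almost all points of $K^s(x)\cap K^s(x')$. These are infinitely many curves transverse to the $s$-axis, so $x\sim x'$ by the identity theorem. For the same reason, the second statement follows once we show that $\Sigma_x$ contains the stable germ of almost every $y\in K^u(x)$.

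By Lemma~\ref{lem:line}, the field $v_x$ is tangent to $\Sigma_x$. As $V^0_x\ne\{0\}$, we have $\ell_y(v_x)=0$. Hence
\begin{equation}\label{eq:tangent}
E^s(y)\text{ is tangent to $\Sigma_x$ for almost every }y\in K^u(x).
\end{equation}

In the chart of $y$, write $\Sigma_x$ as $c=G(u,s)$, so that $G(u,0)=0$. Suppose that $\varphi(s)=G(0,s)$ has finite order $b\ge1$ at $0$. Apply Lemma~\ref{lem:share} to $f^{-1}$, with the single point $y$ and $n_m=\lceil2Rbm\rceil$. Almost surely, for infinitely many $m$, it gives typical points $x'=\Psi_x(0,0,\delta)\in K^s(x)$ and $y'\in K^u(x')$ such that $e^{-Rm}\le|\delta|\le Ce^{-m}$ and $y'$ has the name of $y$ on $[0,n_m]$.

In the chart of $y$, the stable manifold of $y'$ is a graph $(\sigma_u(s),\sigma_c(s))$. Put $\tau=\sigma_c(0)$. By Lemma~\ref{lem:mane}, the norms of $\sigma_u$ and $\sigma_c-\tau$ are at most $|\tau|/10+2^{-n_m}$. By Lemma~\ref{lem:line}, the $s$-coordinate $s'$ of $y'$ is comparable to $\delta$. In particular $2^{-n_m}\le C|s'|^b$.

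Since $x\sim x'$, the point $y'$ lies on $\Sigma_x$. This gives $|\tau|\le C(|\varphi(s')|+2^{-n_m})\le C|s'|^b$. By \eqref{eq:tangent} at $x'$, the stable manifold of $y'$ is tangent to $\Sigma_x$ at $y'$. This gives
$$|\varphi'(s')|\le C(|\tau|+2^{-n_m})\le C|s'|^b.$$
But $|\varphi'(s')|$ is comparable to $|s'|^{b-1}$, and $s'\to0$. This contradiction shows that $\varphi\equiv0$.
\end{proof}

\section{Intermediate Entropies and Non-Twisting Measures}\label{sec:glue}

We keep the assumptions of Section~\ref{sec:flat} and fix a block $K$ of positive measure. Jumps inside one surface can be shadowed.

\begin{lemma}\label{lem:shadow}
Let $\rho>0$ and let $B\subset K$ have small enough diameter. Let $(y^k)_{k\ge0}$ be a sequence of typical points such that, for each $k$, either $y^{k+1}=fy^k$, or $fy^k$ and $y^{k+1}$ are in $B$ and $fy^k\sim y^{k+1}$. Then some $z\in M$ satisfies $\dist(f^kz,y^k)\le\rho$ for all $k\ge0$.
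\end{lemma}

\begin{proof}
Start with $\gamma_0=0$ in the chart of $y^0$. Let $\gamma_{k+1}$ be $\ST_{y^k}\gamma_k$, read in the chart of $y^{k+1}$. We check inductively that $|\gamma_k|$ is small and that the germ of $\gamma_k$ at $u=0$ lies in $\Sigma_{y^k}$. The second property passes from $k$ to $k+1$ by the invariance of the surfaces and by analytic continuation. It forces $\tau(\gamma_k)=0$, because $G_x(0,s)=0$. So by \eqref{eq:T}, $|\gamma_{k+1}|\le|\gamma_k|/2+\zeta$, where $\zeta$ tends to $0$ with the diameter of $B$.

The real graphs of the $\gamma_k$ over $[-\rho/4,\rho/4]$ are thus within $\rho$ of $y^k$, and the image of each contains the next. Take $z$ in the intersection of their preimages.
\end{proof}

We can now cut typical orbits into long segments and glue them in a new order. To lower the entropy, we give each segment a label, and we try to follow it by a segment with the same label. The labels are chosen as in the leftover hash lemma \cite{ILL}.

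\begin{proof}[End of the proof of Theorem~\ref{thm:reduction}]
Let $0<\eta<h_0/3$. It is enough to obtain the conclusion with errors $O(\eta)$, where the constants depend only on $h$. Choose a finite partition $P$ with $\mu(\partial P)=0$ and $h^*(\operatorname{diam}P)<\eta$, so that $h_\mu(f,P)>h-\eta$. Choose a small $\rho>0$, and then a set $B$ of positive measure as in Lemma~\ref{lem:shadow}.

For $x\in B$, let $\varsigma(x)$ be the function whose graph is $\Sigma_x$ in one fixed chart, so that $x\sim y$ exactly when $\varsigma(x)=\varsigma(y)$. Let $f_B$ be the first return map and $\mu_B$ the normalized restriction of $\mu$.

For large $N$, let $\pi$ be the product of $\mu_B$ with the uniform measure on $\{N,N+1\}$. A point $(x,i)$ represents the orbit segment that starts at $x$ and ends just before $f_B^ix$. Let $W$ be its $P$-name, and put
$$\varsigma^-=\varsigma(x),\qquad\varsigma^+=\varsigma(f^i_Bx).$$
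These two variables have the same law. The mean length of a segment is $n=(N+\frac12)/\mu(B)$, and the length divided by $n$ tends to $1$ in probability. By Abramov's formula, $H(W)\le(h+o(1))n$.

\begin{claim}\label{cl:spread}
With probability tending to $1$, the conditional probability of the observed name $W$ given $\varsigma^-$ is at most $e^{-(h-2\eta)n}$. The same holds given $\varsigma^+$.
\end{claim}

\begin{proof}
By Proposition~\ref{prop:joint}, $\mu^u_x\{y\in B;\ \varsigma(y)=\varsigma(x)\}>0$ for almost every $x\in B$. So the probability of $P_{[0,k]}(x)$ given both $\xi^u$ and $\varsigma$ is at most $C(x)\mu^u_x(P_{[0,k]}(x))$. The probability given $\varsigma$ alone, divided by the probability given both, has mean at most $1$. Now apply Lemma~\ref{lem:info} with $k/n$ slightly less than $1$, so that $W$ determines this name with high probability. For $\varsigma^+$, use $\xi^s$ and the past of the endpoint.
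\end{proof}

Put $Q=\lfloor e^{(h-h_0)n}\rfloor$, and give each name an independent uniform label in $\{1,\dots,Q\}$. Consider a measure on names with mass at most $1$ and atoms at most $p$. By the Cauchy--Schwarz inequality, its image is at expected $\ell^1$-distance at most $\sqrt{Qp}$ from the uniform measure of the same mass. Since $Qe^{-(h-2\eta)n}\to0$, Claim~\ref{cl:spread} lets us fix a labelling $\chi=\chi(W)$ such that the laws of $\chi$ given $\varsigma^-$, and given $\varsigma^+$, are on average $o(1)$-close to uniform.

Define a Markov chain on segments as follows.
\begin{itemize}
\item With probability $\eta$, the next segment starts at the endpoint $f^i_Bx$, with a new uniform value of $i$.
\item Otherwise, let $\varsigma$ be the current value of $\varsigma^+$. Take a maximal coupling of the law of $\chi$ given $\varsigma^+=\varsigma$ with the law of $\chi$ given $\varsigma^-=\varsigma$, and use it to draw a new label $\chi'$ from the current label. Draw the next segment from $\pi$ conditioned on $\varsigma^-=\varsigma$ and $\chi=\chi'$.
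\end{itemize}
Both moves preserve $\pi$. The chain is ergodic, because a set invariant under the first move comes from a subset of $B$ that is invariant under $f_B^N$ and $f_B^{N+1}$.

Let $h'$ be the entropy of the process of names $(W_k)$. Consecutive labels differ with probability at most $\eta+o(1)$, and $H(\chi)\ge(1-o(1))\log Q$. Hence
$$h'\le H(\chi_1|\chi_0)+H(W)-H(\chi)\le(h_0+\eta h+o(1))n.$$
On the other hand, conditioning on the previous segment, on the type of the move and on $\chi'$, and using Claim~\ref{cl:spread}, we get
$$h'\ge(1-\eta)\big(H(W|\varsigma^-)-\log Q\big)\ge(1-\eta)(h_0-2\eta-o(1))n.$$

Concatenating the segments gives an ergodic stationary process $(y^k)$ in $M$, and $y^0$ has law $\mu$ by Kac's formula. By Abramov's formula, its $P$-name together with the positions of the cuts has entropy $h'/n$. The cuts have density $1/n$, so they carry entropy $o(1)$. For large $N$, the $P$-name of $(y^k)$ therefore has entropy $h_0+O(\eta)$.

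The pairs $((y^k)_{k\ge0},z)$ with $\dist(f^kz,y^k)\le\rho$ for all $k$ form a compact forward invariant subset of $M^{\mathbb N}\times M$. By Lemma~\ref{lem:shadow}, its projection contains almost every sample of our process. So the law of the process lifts to an ergodic invariant measure on this set. Let $\nu$ be the law of $z$. It is ergodic for $f$, and it is $\eta$-close to $\mu$ if $\rho$ is small.

The points $z$ and $y^0$ can lie in different atoms of $P$ only if $y^0$ is within $\rho$ of $\partial P$. So for small $\rho$, the entropies of their $P$-names differ by less than $\eta$. By (E1), $h_\nu(f)=h_0+O(\eta)$. This completes the proof of Theorem~\ref{thm:reduction}, and hence of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
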